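\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\calE}{\mathcal E}
\newcommand{\calT}{\mathcal T}
\newcommand{\calK}{\mathcal K}
\newcommand{\calG}{\mathcal G}
\newcommand{\calU}{\mathcal U}
\newcommand{\calN}{\mathcal N}
\newcommand{\calY}{\mathcal Y}
\newcommand{\DD}{\mathbb D}
\newcommand{\RR}{\mathbb R}
\newcommand{\dist}{\mathfrak d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{\sc Stationary self-gravitating rings and their transition to the extreme Kerr black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the stationary Einstein--Vlasov and Einstein--Euler systems admit a quasi-stationary transition to a black hole. For any matter model whose polytropic index is bounded near the cut-off, we construct a connected family of regular, asymptotically flat, rigidly rotating rings with fixed maximal pressure. Along the family the redshift diverges, the mass stays bounded, and the metric converges to the extreme Kerr exterior. A second limit yields rotating circular cosmic strings. The proof treats the field equations as a harmonic map problem with sources, for which we obtain estimates that are uniform up to the black hole.
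\end{abstract}

\section{Introduction}\label{intro}

This paper concerns isolated equilibrium states of self-gravitating matter, and the question of how close such a state can come to being a black hole. The gravitational field is a Lorentzian metric $g$ on $\RR\times\RR^3$ that satisfies
\begin{equation}\label{einstein}
G_{ab}=8\pi T_{ab}
\end{equation}
in geometrized units. The matter is either a collisionless gas, whose distribution function $f$ is constant along timelike geodesics, or a perfect fluid with energy density $\varepsilon$ and pressure $p$. We denote the total mass by $M$ and the angular momentum by $J$.

In spherical symmetry the equilibrium problem consists of ordinary differential equations, and a central issue is whether a given matter model produces bodies of finite extent. Heinzle, Rendall and Uggla~\cite{hru}, extending~\cite{rr}, gave Newtonian criteria in terms of a polytropic index function and suggested carrying them over to general relativity; this was done in~\cite{fhu}. Spherical bodies, however, stay a definite distance away from black holes, since $2M$ cannot exceed $8/9$ of the areal radius~\cite{buchdahl,andreasson}.

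Rotation has long been expected to close this gap. Bardeen and Wagoner~\cite{bw} found that infinitely thin rigidly rotating discs of dust approach the extreme Kerr solution, $J=M^2$, as their redshift diverges. The exact disc solution of Neugebauer and Meinel~\cite{nm} confirmed this. Meinel~\cite{meinel} showed that no other Kerr black hole can be the limit of rigidly rotating fluid bodies. For three-dimensional bodies the evidence for such a \emph{quasi-stationary transition} is numerical. It was observed for fluid rings in~\cite{akm,fha}. For collisionless matter the computations of Ames, Andr\'easson and Logg~\cite{aal} approach the black hole but turn away before reaching it, towards configurations that resemble cosmic strings. The review~\cite[Sections 3.2.2 and 3.2.3]{aa} lists the existence of both limits as open problems. The existence theorems for rotating bodies in~\cite{heilig,makino,akr} concern slow rotation near the Newtonian limit, and in~\cite{jabiri} a small amount of matter surrounds a black hole that is already present.

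We prove that both limits occur, for collisionless matter and for fluids. The only assumption is that the polytropic index function is non-negative and bounded at low pressure; the size of the bound is irrelevant. The transition takes place at a fixed equation of state and a fixed, sufficiently small, maximal pressure, and it ends at a black hole of finite mass.

The bodies are thin rings, and their field has three regions. The cross-section of the matter is close to a Newtonian cylinder, as for Ostriker's rings~\cite{ostriker}. The outer field is strong, but it is governed by a harmonic map into the hyperbolic plane, and we control it by comparison with a model map, following Weinstein~\cite{weinstein}. Near the ring this map resembles the string solutions of~\cite{gsvy}. Between these regions lies a long neck that carries a finite amount of harmonic map energy. Seen from outside, that energy is a deficit angle, and by adjusting the length of the neck it can be given any value in $(0,2\pi)$. The key step is to show that the deficit angle needed for equilibrium stays in a compact subset of this interval all the way to the black hole.

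Section~\ref{matter} describes the matter models. In Section~\ref{formulation} we reformulate the field equations and construct the model map. Section~\ref{analysis} analyses the field generated by prescribed sources. In Section~\ref{limit} we make the sources self-consistent, and state and prove the main results, Theorems~\ref{main} and~\ref{string}. Section~\ref{outlook} contains examples and open questions. Local estimates and the Newtonian cross-section are treated in two appendices.

\section{Distribution functions and equations of state}\label{matter}

We parametrize a barotropic fluid by the logarithmic enthalpy $h=\int_0^p dp/(\varepsilon+p)$. Thus $p'(h)=\varepsilon+p$, and we set $\varepsilon=p=0$ for $h\le0$. In analogy with~\cite{hru}, the polytropic index function is $n(h)=h\varepsilon'(h)/\varepsilon(h)$. Our standing assumption is
\begin{itemize}
\item[(H)] on some interval $(0,h_0)$ the function $\varepsilon$ is positive and locally Lipschitz, and $0\le n(h)\le n_+$ for some finite $n_+$.
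\end{itemize}
We may take $n_+\ge2$. The density is allowed to jump at $h=0$.

In a rigidly rotating body the four-velocity is $K/|K|$, where $K=\partial_t+\Omega\,\partial_\varphi$ is a Killing field and $|K|^2=-g(K,K)$. Then $\nabla^aT_{ab}=(\varepsilon+p)\,\partial_b(h+\log|K|)$, so the Euler equations reduce to
\begin{equation}\label{euler}
e^h|K|=E_0=\mathrm{const}.
\end{equation}
When $t$ is normalized at infinity, $1/E_0-1$ is the redshift of zero angular momentum photons emitted from the surface.

We write $L^{\infty-}$ for the intersection of all Lebesgue spaces with finite exponent, and similarly $W^{2,\infty-}$. A \emph{ring} is a stationary, axisymmetric, asymptotically flat solution of~\eqref{einstein} and~\eqref{euler} on $\RR\times\RR^3$ with the following properties. The matter fills a solid torus around the axis. The lapse has a positive lower bound and the shift is tangent to the orbits of $\partial_\varphi$, so there is no horizon. The metric is locally of class $W^{2,\infty-}$, is smooth outside the matter, and is $C^2$ everywhere if $\varepsilon$ is H\"older continuous across $h=0$.

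Collisionless matter is included as follows. For a particle of unit mass and momentum $\mathbf p$, the energy $E=-g(K,\mathbf p)$ is conserved. Put
\begin{equation}\label{ansatz}
f=\phi(\calE),\qquad \calE=1-E/E_0,
\end{equation}
over the body, and $f=0$ elsewhere. Here $\phi$ is measurable, vanishes for $\calE\le0$, and satisfies
\begin{equation}\label{phicond}
C^{-1}\calE^{\kappa}\le\phi(\calE)\le C\calE^{\kappa}\quad\text{for small }\calE>0,\qquad\text{with some }\kappa>-1 .
\end{equation}
Since $E\ge|K|$, a particle with $\calE>0$ cannot reach the surface $h=0$. Hence $f$ is constant along geodesics. It is isotropic in the rest frame of $K$, so its energy-momentum tensor is that of a fluid with
\[
\varepsilon=4\pi\int_0^h\phi(1-e^{s-h})\,e^{3s}(e^{2s}-1)^{1/2}ds,\qquad
p=\frac{4\pi}3\int_0^h\phi(1-e^{s-h})\,e^{s}(e^{2s}-1)^{3/2}ds .
\]
Differentiating these convolutions gives $p'=\varepsilon+p$ and $0\le\varepsilon'\le Ch^{\kappa+1/2}$, while $\varepsilon\ge h^{\kappa+3/2}/C$. So (H) holds and $\varepsilon$ is H\"older continuous. Every ring for this equation of state is therefore a solution of the Einstein--Vlasov system, and it suffices to treat fluids.

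The maximal enthalpy will be a small number $\delta$. By (H), the rescaled density $\beta_\delta(s)=\varepsilon(\delta s)/\varepsilon(\delta)$ belongs to the set $\calG$ of non-decreasing functions $\beta$ on $(-\infty,2]$ such that $\beta=0$ for $s\le0$, $\beta(1)=1$, and $s^{-n_+}\beta(s)$ is non-increasing for $s>0$. This set is convex, and it is compact under locally uniform convergence on $(0,2]$. With $\hat\beta(s)=\int_0^s\beta$ we have
\begin{equation}\label{pscale}
p(\delta s)=\delta\,\varepsilon(\delta)\hat\beta_\delta(s)\,(1+O(\delta))\le C\delta\,\varepsilon(\delta s).
\end{equation}
For $\beta\in\calG$ let $\theta_\beta$ be the radial solution on $\RR^2$ of
\begin{equation}\label{cylinder}
-\Delta\theta=b\,\beta(\theta),\qquad\theta(0)=1 .
\end{equation}
It has a zero, because positive superharmonic functions on the plane are constant. We fix $b=b_\beta>0$ so that this zero lies at radius $1/2$. Let $\DD$ be the closed unit disc. Both $b_\beta$ and $\theta_\beta\in C^1(\DD)$ depend continuously on $\beta$.

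\section{Harmonic map formulation}\label{formulation}

We write the metric as
\begin{equation}\label{metric}
g=X(d\varphi-\omega\,dt)^2+X^{-1}\big(-W^2dt^2+e^{2\gamma}(d\rho^2+dz^2)\big),\qquad X=e^u .
\end{equation}
The coefficients are functions of $\zeta=\rho+iz$ in the half-plane $\Pi=\{\rho>0\}$. Differential operators and integrals refer to the flat metric of $\Pi$ unless stated otherwise, and $\partial=\frac12(\partial_\rho-i\partial_z)$. Define
\[
\eta=\frac{X^2}{W}(-\omega_z,\omega_\rho),\quad \eta_\zeta=\tfrac12(\eta_\rho-i\eta_z),\quad F=e^{-2u}|\eta|^2,\quad v=\frac{X}{W}(\Omega-\omega),\quad\Gamma^2=\frac1{1-v^2}.
\]
Then $|K|^2=W^2(1-v^2)/X$.

We allow a constant factor $\Lambda>0$ on the right of~\eqref{einstein}. It is removed at the end by passing to the metric $\Lambda g$, which does not change the equation of state. With $S=8\pi\Lambda We^{2\gamma-u}$, the Einstein equations consist of
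\begin{subequations}\label{sys}
\begin{align}
&\Delta W=f_1,\label{eqW}\\
&\dv(W\nabla u)+WF=-f_2,\qquad \dv(We^{-2u}\eta)=0,\qquad\curl\eta=-f_3,\label{eqmap}\\
&-\Delta\gamma=\tfrac14(|\nabla u|^2+F)+f_4/W,\label{eqgamma}
\end{align}
\end{subequations}
where
\begin{equation}\label{sources}
\begin{aligned}
f_1&=2Sp,& f_2&=S\,[\varepsilon-p+2(\varepsilon+p)\Gamma^2v^2],\\
f_3&=2S(\varepsilon+p)\Gamma^2vX/W,\quad& f_4&=S\,[\varepsilon+(\varepsilon+p)\Gamma^2v^2],
\end{aligned}
\end{equation}
together with the trace-free meridional equation
\begin{equation}\label{Q}
Q:=2\,\partial\gamma\,\partial W-\partial^2W-\tfrac12W\big((\partial u)^2+e^{-2u}\eta_\zeta^2\big)=0 .
\end{equation}
Differentiating $Q$ and using only \eqref{sys} and \eqref{sources} gives the Bianchi identity
\begin{equation}\label{bianchi}
\bar\partial Q=-\tfrac12S(\varepsilon+p)\,\partial(h+\log|K|).
\end{equation}
In vacuum $\eta=\nabla\calY$ locally, and \eqref{eqmap} says that $(u,\calY)$ is a harmonic map, with weight $W$, into the hyperbolic plane with metric $du^2+e^{-2u}d\calY^2$.

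The Komar angular momentum of $g$ is $\frac18\int f_3$, and we normalize it to $1$. The physical metric $\Lambda g$ then has $J=\Lambda$. We place the ring at $\zeta=1$ and require $W\sim\rho$ and $X\sim R^2\rho^2$ at infinity, where $R$ is a parameter. For $R>0$ the \emph{normalized} quantities
\[
\hat t=t/R,\qquad\hat\zeta=R\zeta,\qquad\hat\omega=R\omega
\]
are then asymptotically Minkowskian, and $R$ is the coordinate radius of the ring. In our coordinates the extreme Kerr metric of unit mass has $W=\rho$, $X=X_K$, $\eta=\nabla\calY_K$, where (see e.g.~\cite{dain})
\[
X_K=(1-\mu^2)\Big(\tilde r^2+1+\frac{2\tilde r(1-\mu^2)}{\tilde r^2+\mu^2}\Big),\qquad
\calY_K=2\mu^3-6\mu-\frac{2\mu(1-\mu^2)^2}{\tilde r^2+\mu^2},
\]
$\tilde r=1+R|\zeta|$ and $\mu=z/|\zeta|$. The horizon is at $\hat\zeta=0$, where $\hat\omega\to1/2$. For $R=0$ the same formulas give the near-horizon geometry~\cite{bh}.

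We first regard the sources as given. Fix $R_0$, $C_0$ and $0<k_-<k_+<1$. A \emph{datum} consists of $R\in[0,R_0]$, $k\in[k_-,k_+]$, and measurable functions $s_1,\dots,s_4$ of $y=y_1+iy_2\in\DD$, even in $y_2$, with
\[
0\le s_i\le C_0,\qquad \int s_1\ge C_0^{-1},\qquad\int s_2\ge C_0^{-1},\qquad\int s_3=8 .
\]
For small $\delta>0$ set
\[
m=\frac{\delta^2}{2\pi}\int s_1,\qquad d=\frac{\delta}{2\pi}\int s_2,\qquad c=\frac4\pi,\qquad L=\frac{1-k}{m},\qquad a=2e^{-L},
\]
\[
\zeta-1=w=re^{i\vartheta}=ay,\qquad\tau=\log\frac2r,\qquad (f_1,f_2,f_3,f_4)=a^{-2}(\delta^2s_1,\delta s_2,s_3,\delta s_4).
\]
The sources are supported in the \emph{core} $r\le a$, that is $\tau\ge L$. The \emph{neck} is the region $a\le r\le1/4$. Note that $L$ is of order $\delta^{-2}$. Until Section~\ref{limit}, all constants and error terms are uniform in $\delta$ and in the datum, and in particular in $R$.

Let $\Phi[f](\zeta)=\frac1{2\pi}\int\log\frac{2}{|\zeta-\zeta'|}f(\zeta')$. We solve \eqref{eqW} by
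\[
W=\rho-\Phi[f_1](\zeta)+\Phi[f_1](-\bar\zeta)=:\rho B .
\]
Then
\begin{equation}\label{West}
W=1-m\tau+O(r+\delta^2a/r)\ \text{ in the neck},\qquad W=k+O(\delta^2)\ \text{ in the core},
\end{equation}
and the errors obey the same bounds after applying $r\nabla$ and $a\nabla$, respectively. For $r\ge1/4$ the function $B$ is smooth and even in $\rho$, and $B-1=O(\delta^2(1+|\zeta|)^{-2})$ with the corresponding bounds on derivatives. In particular $C^{-1}\le B\le1$ on $\Pi$.

We now construct a model $(u_0,\eta_0)$ for \eqref{eqmap}. Let $\chi_0$ be a smooth non-increasing function, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,1]$. For $\tau\le L$ put
\[
\tilde\tau=-\frac1m\log(1-m\tau),\qquad
U(\tau)=\log\frac c{2d}+d\tilde\tau+\chi_0(\tau/L)\log(1-e^{-2d\tilde\tau}),
\]
and continue $U$ linearly, with slope $d/k$, for $\tau>L$. For $\tau\le L/2$ this means $e^U=(c/d)\sinh(d\tilde\tau)$. In the neck $U$ is increasing and
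\begin{equation}\label{Uest}
e^U\ge c\tau,\qquad U'=\frac d{1-m\tau}+O(1/\tau),\qquad C^{-1}\le\delta U\le C\ \text{ on }[L/4,L].
\end{equation}
For $r\le1/4$ set
\[
u_0=U(\tau)+k^{-1}(\Phi[f_2]-d\,\tau),\qquad\eta_0=(-\partial_z,\partial_\rho)\Phi[f_3].
\]
Thus $\curl\eta_0=-f_3$ and $\dv\eta_0=0$. In the neck $u_0=U+O(\delta a/r)$ and $\eta_0=-c\nabla\vartheta+O(a/r^2)$.

Off the core and the segment $(0,1]$, this $\eta_0$ has a potential that is odd in $z$, with boundary values $\mp4$ on the upper and lower sides of the segment. These are also the values of $\calY_K$ on the upper and lower halves of the axis. Using a fixed partition of unity, even in $\rho$ and $z$, we join $u_0$ and this potential to $(2\log\rho,-4\operatorname{sgn}z)$ near the rest of the segment $[0,1]$, and to $(\log X_K,\calY_K)$ away from the segment. This defines $(u_0,\eta_0)$ on $\Pi$, equal to the Kerr data for $|\zeta|\ge3$. Near the axis, $u_0-2\log\rho$ is smooth and even in $\rho$, and $\eta_0$ is the gradient of $\rho^4$ times such a function.

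The residual of a pair $(u,\eta)$ is
\[
\calT(u,\eta)=\big(\dv(W\nabla u)+We^{-2u}|\eta|^2+f_2,\ e^u\dv(We^{-2u}\eta)\big).
\]

\begin{lemma}\label{residual}
The residual $\calT_0$ of the model satisfies
\[
|\calT_0|\le C\begin{cases}
\rho\,(1+|\zeta|)^{-4},& r\ge1/4,\\[2pt]
r^{-2}\Big(r+\dfrac{m\tau d^2}{\sinh^2(d\,\tau)}+\delta^3\dfrac ar\Big),& a\le r\le1/4,\\[6pt]
\delta^3a^{-2},& r\le a .
\end{cases}
\]
On $r\le1/4$, the integral of $\tau$ times this radial majorant is bounded.
\end{lemma}

\begin{proof}
On bounded parts of $\{r\ge1/4\}$ the estimate follows from the form of the model near the axis. For $|\zeta|\ge3$ the model solves the equations with weight $\rho$, so $\calT_0=\rho\,(\nabla B\cdot\nabla u_0,\,e^{-u_0}\nabla B\cdot\eta_0)$. There we use $|\nabla(u_0-2\log\rho)|+e^{-u_0}|\eta_0|\le C/|\zeta|$, which holds uniformly in $R$.

In the neck, first replace $W,u_0,\eta_0$ by $W_0=1-m\tau$, $U$ and $-c\nabla\vartheta$. The second component of the residual then vanishes, and $r^2$ times the first is $(W_0U')'+W_0c^2e^{-2U}$. For $\tau\le L/2$ this equals $(W_0-W_0^{-1})d^2/\sinh^2(d\tilde\tau)$. For $\tau\ge L/2$ it is $O(d^2e^{-2d\tau})$, and there $m\tau\ge1/C$. The replacement changes $r^2\calT_0$ by
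\[
O\big(r+(\delta^3+\delta^2/\tau+e^{-U})\,a/r\big).
\]
If $\tau\le L/2$ then $a/r\le r$. If $\tau\ge L/2$ the inner bracket is $O(\delta^3)$.

In the core, $u_0-\Phi[f_2]/k$ is constant, $a|\eta_0|\le C$ and $e^{-u_0}\le e^{-1/(C\delta)}$, so \eqref{West} gives the bound. Finally, the term $r$ contributes $O(1)$ to the weighted integral, and the other terms contribute $O(m/d+\delta^3L)=O(\delta)$.
\end{proof}

\section{Harmonic map analysis}\label{analysis}

For two pairs with $\eta_1-\eta_2=\nabla Y$, define their hyperbolic distance $\dist$ by
\[
\cosh\dist=\cosh(u_1-u_2)+\tfrac12e^{-u_1-u_2}Y^2 .
\]
It satisfies, in the weak sense,
\begin{equation}\label{comparison}
\dv(W\nabla\dist)\ge-|\calT(u_1,\eta_1)|-|\calT(u_2,\eta_2)| .
\end{equation}
For $f_2=f_3=0$ this is the usual consequence of the convexity of the distance in non-positive curvature~\cite{sy,weinstein}. That computation is pointwise and involves only $\eta_i$ and $\dv\eta_i$. At a given point these can be matched by gradients, so $f_3$ has no effect. The term $f_2$ adds to the tension field $-f_2$ times the gradient of the Busemann function $-u$. This function is convex and $f_2\ge0$, so its contribution to the right side of \eqref{comparison} is non-negative and may be dropped.

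On axisymmetric functions, $\rho^{-1}\dv(W\nabla\,\cdot\,)$ is the uniformly elliptic operator $\dv_{\RR^3}(B\nabla\,\cdot\,)$. The axis and the circle $\zeta=1$ have zero capacity in $\RR^3$, so they can be ignored when the maximum principle is applied to bounded functions.

\begin{proposition}\label{global} \textbf{(Global bound)}.
For small $\delta$ and every datum, \eqref{eqmap} has exactly one solution $(u,\eta=\eta_0+\nabla Y)$, with $u,Y\in W^{2,\infty-}_{\rm loc}(\Pi)$, whose distance $\dist$ from the model is bounded and tends to zero at infinity. It satisfies
\begin{equation}\label{dbound}
\dist\le\frac{C}{1+|\zeta|}.
\end{equation}
The function $u$ is even and $Y$ is odd in $z$. They depend continuously in $C^1_{\rm loc}$ on the datum, with the $s_i$ varying in $L^1$.
\end{proposition}

\begin{proof}
Let $\psi\ge0$ be the decaying solution on $\RR^3$ of $\dv_{\RR^3}(B\nabla\psi)=-|\calT_0|/\rho$. The Green function of this operator is at most $C/|x-x'|$~\cite{lsw}. Near the ring its average over rotations is thus at most $C\log(2/|\zeta-\zeta'|)$. The logarithmic potential of a non-negative radial function is largest at the centre. Hence Lemma~\ref{residual} gives $\psi\le C/(1+|\zeta|)$.

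On a large smooth domain with compact closure in $\Pi$, impose $u=u_0$ and $Y=0$ at the boundary. Given $u\in C^1$, solve the linear equation $\dv(We^{-2u}(\eta_0+\nabla Y))=0$ for $Y$. Then solve the first equation of \eqref{eqmap}, with $F$ frozen, for a new $u$. This defines a compact map of $C^1$ to itself. Replacing $\eta_0$ by $s\eta_0$, $0\le s\le1$, deforms it to a constant map. The fixed points are bounded along this deformation, by \eqref{comparison} applied with $(u_0,s\eta_0)$ and by Lemma~\ref{interior}. So the Leray--Schauder theorem provides a solution for $s=1$, and \eqref{comparison} gives $\dist\le\psi$. Exhausting $\Pi$ and using Lemma~\ref{interior} proves existence and \eqref{dbound}.

The distance between two solutions is a bounded subsolution that vanishes at infinity, so it is zero. Symmetry and continuous dependence follow from uniqueness and compactness.
\end{proof}

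The second equation of \eqref{eqmap} determines $\omega$ on $\Pi$ up to a constant. On $r>1/4$, where $W$ is harmonic and $\nabla W\ne0$, we define an exterior conformal factor by the usual quadrature:
\begin{equation}\label{gammae}
\gamma_e=\xi+u+\log\frac{|\nabla W|}{W},\qquad
\partial\xi=\frac{W}{4\,\partial W}\Big(\big(\partial(u-2\log W)\big)^2+e^{-2u}\eta_\zeta^2\Big),\qquad\xi|_{\rho=0}=0 .
\end{equation}

\begin{lemma}\label{exterior}
The functions $W,u,\omega,\gamma_e$ define a smooth vacuum metric on $r>1/4$, including the axis, and there
\begin{equation}\label{omegalip}
|\nabla\omega|\le C(1+R|\zeta|)^{-2}.
\end{equation}
For $R>0$ the constant in $\omega$ can be chosen so that the metric is asymptotically flat. For large $|\hat\zeta|$, with the corresponding bounds on derivatives,
\begin{equation}\label{asympt}
\log\frac{X}{R^2\rho^2}=\frac{2\hat M}{|\hat\zeta|}+O(|\hat\zeta|^{-3/2}),\qquad\hat\omega=O(|\hat\zeta|^{-3}),\qquad |B-1|+|\xi|=O(|\hat\zeta|^{-2}),
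\end{equation}
where $\hat M$ is the mass of $g$.
\end{lemma}

\begin{proof}
By \eqref{dbound}, Lemmas~\ref{interior} and~\ref{axis} apply on bounded sets. On an annulus $|\zeta|\sim s\ge3$ they apply uniformly after dividing $\zeta$ and $W$ by $s$, and $X$ and the twist potential by $(1+Rs)^2$. This proves \eqref{omegalip} and shows that $u-2\log\rho$ and $\omega$ are smooth and even in $\rho$.

The equation for $\xi$ is equivalent to $Q=0$. The vacuum equations imply its integrability condition and \eqref{eqgamma}. The period of $d\xi$ around the ring vanishes by the symmetry $z\mapsto-z$. Moreover $\xi$ is smooth, even in $\rho$ and constant on the axis, and $\xi=0$ there is the condition for the metric to be smooth.

Let $R>0$. By \eqref{omegalip}, $\hat\omega$ has a limit at infinity, which we set to zero. It solves the uniformly elliptic equation \eqref{five} in $\RR^5$, so comparison with the Green function gives its decay. By \eqref{dbound}, $\log(X/R^2\rho^2)=O(1/|\hat\zeta|)$. Scaled Schauder estimates and \eqref{three} show that its Laplacian in $\RR^3$ is $O(|\hat\zeta|^{-4})$, which gives the expansion. The bound on $\xi$ follows by integration along arcs from the axis.
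\end{proof}

Since \eqref{asympt} is uniform, $\hat M$ is continuous under all the limits taken below.

\begin{proposition}\label{neck} \textbf{(Neck and core)}.
For $12\le\tau_0\le L/2$,
\begin{equation}\label{neckenergy}
\int_{\tau>\tau_0}(|\nabla u|^2+F)=\frac{2\pi d^2}{m}\Big(\frac1k-1\Big)+O(\tau_0^{-1/2}+\delta^2\tau_0).
\end{equation}
On each disc $|y|\le y_*$, with constants depending on $y_*$,
\begin{equation}\label{coreest}
u=U(L)+O(1),\qquad a|\eta|\le C,\qquad a|\nabla(u-u_0)|\le C\delta^{3/2}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{dbound}, $\tilde u=u-u_0$ and $e^{-u}Y$ are bounded. With $F_0=e^{-2u_0}|\eta_0|^2$, and $\calT_0^1$ the first component of $\calT_0$,
\begin{equation}\label{utilde}
\dv(W\nabla\tilde u)=W(F_0-F)-\calT_0^1 .
\end{equation}
Let $\chi(\tau)$ rise linearly from $0$ to $1$ on $[\tau_0/4,\tau_0/2]$. Testing $\dv(We^{-2u}\eta)=0$ with $\chi^2Y$ and using \eqref{Uest} gives
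\[
\int\chi^2F\le C\int(\chi^2F_0+|\nabla\chi|^2)\le C/\tau_0 .
\]
By Lemma~\ref{residual}, the right side of \eqref{utilde} therefore has $L^1$ norm at most $C/\tau_0$ on $\tau>\tau_0/2$. Testing \eqref{utilde} with $\tilde u$ times the square of a similar cut-off yields
\begin{equation}\label{tail}
\int_{\tau>\tau_0}(|\nabla\tilde u|^2+F)\le C/\tau_0 .
\end{equation}
Now \eqref{neckenergy} follows from \eqref{Uest} and $\int_0^L(1-m\tau)^{-2}\,\mathrm d\tau=(1/k-1)/m$.

For \eqref{coreest}, let $I_1(\tau)$ and $I_2(\tau)$ be the integrals of $WF$ and $W|\nabla\tilde u|^2$ over the disc of radius $2e^{-\tau}$, for $L/4\le\tau\le L$. Test the equation for $\eta$ with $Y$ on this disc. On its boundary $u=U+O(1)$, and $Y$ has mean zero because it is odd. Wirtinger's inequality thus bounds the boundary term by $C(-I_1'+e^{-2U})$, and we obtain
\[
I_1\le-CI_1'+C(1+L-\tau)e^{-2U(\tau)} .
\]
On this interval $U'\le C\delta$ and $U\le C/\delta$, whereas $L\ge\delta^{-2}/C$. Integrating from $L/4$ therefore gives
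\[
I_1(\tau)\le C(1+L-\tau)e^{-2U(\tau)},\qquad L/2\le\tau\le L .
\]
So $a\eta$ is bounded in $L^2$ on bounded sets of the $y$-plane. By Lemma~\ref{interior} the coefficient $We^{-2(u-U(L))}$ is bounded in $C^1$ on such sets, and the linear equation for $Y$ gives $a|\eta|\le C$.

It also follows that the right side of \eqref{utilde} is $O(\delta^3)$ in $L^1(\{\tau>L/2\})$, and $O(\delta^3a^{-2})$ pointwise on bounded sets of the $y$-plane. Testing on the same discs with $\tilde u$ minus its boundary mean gives $I_2\le-CI_2'+C\delta^3$ for $\tau\ge L/2$. Hence $I_2\le C\delta^3$ for $\tau\ge3L/4$. The interior gradient estimate for \eqref{utilde} completes the proof.
\end{proof}

The equilibrium of the ring as a whole will be expressed by the vanishing of
\begin{equation}\label{Xi}
\Xi=\oint_{r=1/2}\partial_r\gamma_e+\int_{r<1/2}\Big(\tfrac14(|\nabla u|^2+F)+\frac{f_4}W\Big).
\end{equation}
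This is a localized form of the two-dimensional virial identity of~\cite{bg}.

\begin{proposition}\label{thin} \textbf{(Thin ring limit)}.
Let $\delta\to0$ along any data whose parameters $R$ converge. Then the solutions converge smoothly away from $\zeta=1$ to a vacuum solution with $W=\rho$, which depends only on the limiting value of $R$, and does so continuously. There is a continuous function $D$ on $[0,\infty)$, independent of $R_0$, $C_0$ and $k_\pm$, such that uniformly in the datum
\begin{equation}\label{Xilimit}
\Xi=\frac{\pi d^2}{2m}\Big(\frac1k-1\Big)-D(R)+o(1).
\end{equation}
For $R\ge1$ the mass of the limit satisfies $|\hat M|\le C/R$, with $C$ independent of $R$ and $R_0$.
\end{proposition}

\begin{proof}
The models converge to a pair that depends only on $R$ and equals $(\log c\tau,-c\nabla\vartheta)$ near the ring. By the local estimates a subsequence of solutions converges, and its limit satisfies \eqref{dbound}. By \eqref{comparison} there is only one such limit. This proves convergence, and a diagonal argument gives continuity in $R$. The limit inherits Lemma~\ref{exterior}. By \eqref{tail} it has $\int_{\tau>\tau_0}(|\nabla u|^2+F)\le C/\tau_0$. For the limit solution define
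\begin{equation}\label{Ddef}
-D(R)=\oint_{r=1/2}\partial_r\gamma_e+\frac14\int_{r<1/2}(|\nabla u|^2+F)=\lim_{s\to0}\oint_{r=s}\partial_r\gamma_e .
\end{equation}
The uniform tail bound makes $D$ continuous. To obtain \eqref{Xilimit}, split the integral in \eqref{Xi} at $\tau=\tau_0$, use \eqref{neckenergy} and $\int f_4=O(\delta)$, and let first $\delta\to0$ and then $\tau_0\to\infty$.

For the last claim compare the limit with another pair $(\log X_1,\eta_1)$. Here $\eta_1$ is taken from the limiting model with $R=0$, and $X_1=R^2\rho^2+c\tau\chi$, where $\chi\ge0$ is a fixed cut-off supported in $r<1/2$ and equal to $1$ near the ring. The residual is
\[
\Big(\frac{\dv(\rho\nabla X_1)}{X_1}-\rho\,\frac{|\nabla X_1|^2-|\eta_1|^2}{X_1^2},\ \ \frac{\dv(\rho\eta_1)}{X_1}-2\rho\,\frac{\eta_1\cdot\nabla X_1}{X_1^2}\Big).
\]
The terms of order $r^{-2}$ cancel, so this is $O(R^{-2}/r)$ near the ring and $O(R^{-2}\rho(1+|\zeta|)^{-4})$ elsewhere. The distance between the two pairs is bounded and tends to zero at infinity. As in Proposition~\ref{global}, it is then at most $CR^{-2}/|\zeta|=C/(R|\hat\zeta|)$. Now use \eqref{asympt}.
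\end{proof}

\begin{proposition}\label{deficit} \textbf{(Deficit angle)}.
For every $R\ge0$, including $R=0$, we have $0<D(R)<2\pi$. The meridional metric of the limit solution is conical at the ring, with deficit angle $D(R)$:
\begin{equation}\label{cone}
e^{2\gamma_e-u}=\mathrm{const}\cdot r^{-D/\pi}\big(1+O(r^{1/2})\big).
\end{equation}
\end{proposition}

\begin{proof}
Write $\gamma=\gamma_e$ and $Z_\pm=X\pm i\calY$, where $\calY$ is a local potential of $\eta$; near the ring take $\calY=Y-c\vartheta$. The functions $\omega\pm\rho/X$ are the angular velocities of the two azimuthal null directions. Their derivatives are
\begin{equation}\label{P}
P_\pm:=\partial(\omega\pm\rho/X)=\pm\Big(\frac1{2X}-\frac{\rho\,\partial Z_\mp}{X^2}\Big).
\end{equation}
The vacuum equations give
\begin{equation}\label{Peq}
\bar\partial P_\pm=-\frac{P_\pm+\bar P_\pm}{4\rho}\pm\frac X\rho|P_\pm|^2,\qquad
\partial\gamma=\frac{\rho\,\partial Z_+\partial Z_-}{2X^2}=\frac{\partial Z_+}{2}\Big(\frac1{2X}-P_+\Big).
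\end{equation}

\emph{Behaviour at the ring.} Work in a small disc about $\zeta=1$. There $X$ is comparable to $\tau$, $|Y|\le C\tau$, and $XP_\pm\in L^2$ because the energy is finite. Off the centre, $\partial\gamma$ and $\bar\partial\partial\gamma$ are integrable. So $\partial\gamma$ is the Cauchy transform of an $L^1$ function plus a holomorphic function with at most a simple pole. Hence $\partial\gamma\in L^{3/2}$, and
\[
X^2P_+P_-=-\tfrac14+\rho\,\partial u-2\rho\,\partial\gamma\in L^{3/2}.
\]
By \eqref{Peq}, $\bar\partial P_\pm$ equals $P_\pm$ times an $L^2$ function. Let $\psi_\pm\in H^1$ be the Cauchy transform of that function. Then $e^{-\psi_\pm}P_\pm$ is holomorphic off the centre; this is the similarity principle~\cite{vekua}. By Trudinger's inequality $e^{|\psi_\pm|}\in L^{\infty-}$. So both holomorphic functions are integrable, and so is their product. A double pole is not integrable, and hence one of them has no pole.

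For the corresponding sign $P_\pm\in L^{\infty-}$, and $\bar\partial Z_\pm\in L^{\infty-}$ by \eqref{P}. The function $Z_\pm\pm c\log w$ is single-valued and $O(\tau)$, so it belongs to $W^{1,\infty-}$. Its real part $X\pm c\log r$ is then bounded. Since $X>0$, the sign is $+$.

Write $P=P_+$. By \eqref{Peq}, $P\in W^{1,\infty-}$, and $P$ is real on $z=0$ by symmetry. Schauder estimates on dyadic annuli for $Z_++c\log w$ now give $w\,\partial Z_+=-c+O(r^{1/2})$. Therefore
\begin{equation}\label{gammaexp}
2w\,\partial\gamma=cP(1)-\frac c{2X}+O(r^{1/2}),\qquad w\,\partial u=-\frac c{2X}+O(r^{1/2}).
\end{equation}
By \eqref{Ddef}, $D=-2\pi cP(1)$, and \eqref{cone} follows.

\emph{Lower bound.} By the similarity principle, unless $P\equiv0$, its zeros in $\Pi$ are isolated and have positive index. This includes a possible zero at $\zeta=1$. Let $R>0$. By Lemma~\ref{exterior},
\[
2XP=-1-2\rho\,\partial(u-2\log\rho)+2i\rho\,\eta_\zeta/X
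\]
tends to $-1$ at the axis and at infinity. So $P$ has no zeros, by the argument principle. For $R=0$ the same formula near the axis shows $P\not\equiv0$. A zero would then persist for small $R>0$, because its index is positive, so again there is none. Thus on $z=0$ the real function $P$ never vanishes, and it is negative near the axis. Hence $P(1)<0$ and $D>0$.

\emph{Upper bound.} We use the focusing argument which shows that trapped surfaces are not visible from infinity. Suppose $D\ge2\pi$. By \eqref{gammaexp}, $1+r\partial_r\gamma<0$ on a small circle $\mathcal C_0$ about the ring. That is, $\mathcal C_0$ has negative geodesic curvature with respect to its outward normal in the metric $e^{2\gamma}|d\zeta|^2$. This persists under a small change of $R$, so we may assume that such a circle exists with $R>0$. By \eqref{asympt}, a large circle $\mathcal C_1$ about the origin has positive geodesic curvature.

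The optical metric $\rho^{-2}e^{2\gamma}|d\zeta|^2$ extends smoothly across the axis by reflection, and the axis is a geodesic. Take a shortest path in this metric from the union of $\mathcal C_0$ and its mirror image to $\mathcal C_1$. We may assume that it starts on $\mathcal C_0$. It does not meet the axis: by reflection, or at the endpoint by orthogonality, it would be tangent to the axis and hence contained in it.

The path is the projection of a null geodesic of $-\rho^2dt^2+e^{2\gamma}|d\zeta|^2$. The Ricci tensor of this metric is $\frac12(du\otimes du+e^{-2u}\eta\otimes\eta)\ge0$. By the Raychaudhuri equation the expansion of a wave front does not increase along the ray, and it has the sign of the geodesic curvature of the front. At an interior point of the path, the front leaving $\mathcal C_0$ and the front arriving at $\mathcal C_1$ are both smooth. The first has negative and the second positive curvature. But by minimality the first touches the second from behind, so its curvature is at least that of the second. This is a contradiction.
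\end{proof}

\section{The black hole limit}\label{limit}

Fix $R_0$. By Propositions~\ref{thin} and~\ref{deficit} we can choose $k_\pm$ such that
\[
0<k_-<1-\frac{D(R)}{2\pi}<k_+<1\qquad\text{for all }R\in[0,R_0].
\]
Our unknown is $x=(\theta,q,\ell,v,k)\in C^1(\DD)\times C(\DD)^3\times\RR$, where all functions are even in $y_2$. Here $\theta$ stands for $h/\delta$, while $q$ and $\ell$ stand for $S$ and $vX/W$ divided by their central values. For $\beta\in\calG$ let $\calU_\beta$ be the set
\[
\|\theta-\theta_\beta\|_{C^1}<\varrho,\qquad\|q-1\|_\infty,\ \|\ell-1\|_\infty,\ \|v\|_\infty<\tfrac12,\qquad k_-<k<k_+ .
\]
Since $\calG$ is compact, we can fix $\varrho\in(0,\frac14)$, independently of $\beta$, so that on $\overline{\calU_\beta}$ zero is a regular value of $\theta$ and $\{\theta\ge0\}$ is a topological disc in the interior of $\DD$. For a function $\psi$ on $\DD$ let $\calN\psi=\psi+\lambda y_1+\lambda'$, with the constants determined by
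\[
\int_\DD y_1\,\calN\psi=0,\qquad\max_\DD\calN\psi=1 .
\]

We define a map $\calK_\delta(\cdot,R)$ on the closure of $\calU_{\beta_\delta}$. Put $b=b_{\beta_\delta}$ and $A=2kbq/\varepsilon(\delta)$, evaluate $\varepsilon$ and $p$ at $\delta\theta$, and set
\begin{equation}\label{sdef}
\begin{aligned}
s_1&=2Ap/\delta,& s_2&=A\,[\varepsilon-p+2(\varepsilon+p)\Gamma^2v^2],\\
s_3&=2\nu A(\varepsilon+p)\Gamma^2\ell,\quad& s_4&=A\,[\varepsilon+(\varepsilon+p)\Gamma^2v^2].
\end{aligned}
\end{equation}
The number $\nu$ is fixed by $\int s_3=8$ and lies between positive constants. By \eqref{pscale} this is a datum, with $C_0$ independent of $\delta$ and $x$. Let $W,u,\omega,\gamma_e,\Xi$ be the associated quantities of Sections~\ref{formulation} and~\ref{analysis}.

Let $\chi$ be a fixed cut-off, equal to $0$ for $r\le1/3$ and to $1$ for $r\ge1/2$, and put
\[
H=\tfrac14(|\nabla u|^2+F)+f_4/W+\Delta(\chi\gamma_e),\qquad
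\gamma=\chi\gamma_e+\Phi[H](\zeta)+\Phi[H](-\bar\zeta).
\]
Then $H$ is supported in $r\le1/2$, its integral is $\Xi$, and $\gamma$ solves \eqref{eqgamma}. Choose $\Omega$ so that $(\Omega-\omega)X^2/W^2=\nu/\delta$ at $y=0$. The image $\calK_\delta(x,R)=(\theta^*,q^*,\ell^*,v^*,k^*)$ is given on the core by
\begin{gather*}
v^*=\frac XW(\Omega-\omega),\qquad\ell^*=\frac{\delta\,v^*X}{\nu W},\qquad q^*=\frac{We^{2\gamma-u}}{(We^{2\gamma-u})|_{y=0}},\qquad k^*=k+\frac{\Xi}{2\pi},\\
\theta^*=\calN\Big[\delta^{-1}\Big(\tfrac12u-\log W-\tfrac12\log(1-v^{*2})\Big)\Big].
\end{gather*}

\begin{proposition}\label{fixed}
For small $\delta$, the fixed points $(x,R)$ of $\calK_\delta$ with $0\le R\le R_0$ form a compact set. It has a connected subset on which $R$ takes exactly the values in $(0,R_0]$.
\end{proposition}

\begin{proof}
We first find the limit of $\calK_\delta$ as $\delta\to0$, uniformly in $(x,R)$. By \eqref{West} and \eqref{coreest}, $u$ and $W$ oscillate by $O(\delta)$ on the core, and $\omega$ oscillates by $O(e^{-2U(L)})$. Hence $\ell^*=1+O(\delta)$, and $v^*$ is exponentially small in $C^1(\DD)$. In particular $\theta^*$ is well defined, and \eqref{coreest} gives
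\[
\theta^*=\calN\Phi[s_2/2k]+O(\delta^{1/2})\quad\text{in }C^1(\DD),
\]
where $\Phi$ now acts in the $y$-plane. The function $H$ is bounded in $L^1$, and $a^2H=O(\delta)$ on $|y|\le y_*$. So the oscillation of $\gamma$ on the core is at most $C/y_*+o(1)$ for each large $y_*$, and $q^*\to1$. By Proposition~\ref{global} and the local estimates, $\calK_\delta$ is continuous and compact for fixed $\delta$, including at $R=0$.

With $q_v=q(1+v^2)/(1-v^2)$ and $\beta=\beta_\delta$, \eqref{pscale} gives $s_2=2kbq_v\beta(\theta)+O(\delta)$ and $s_1=4kbq\hat\beta(\theta)+O(\delta)$. Using \eqref{Xilimit} we conclude that $\calK_\delta-\calK^{\beta_\delta}\to0$ uniformly, where
\[
\calK^\beta(x,R)=\Big(\calN\Phi[bq_v\beta(\theta)],\ 1,\ 1,\ 0,\ k+(1-k)\mathcal Z-\frac{D(R)}{2\pi}\Big),\qquad
\mathcal Z=\frac{\big(\int bq_v\beta(\theta)\big)^2}{8\pi\int bq\hat\beta(\theta)} .
\]
This map is compact and jointly continuous in $(\beta,x,R)$, because the zero set of $\theta$ has measure zero.

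By Lemma~\ref{planar}, a fixed point of $\calK^\beta$ has $\theta=\theta_\beta$ and $\mathcal Z=1$, so $k=1-D(R)/2\pi$. Thus there is exactly one fixed point, and it is interior to $\calU_\beta$. By compactness, $\|x-\calK^\beta(x,R)\|$ has a positive lower bound on $\partial\calU_\beta$ that is uniform in $\beta$ and $R$. For $\beta(s)=s_+^2$ the map is Fr\'echet differentiable at its fixed point. An element of the kernel of the derivative of $\mathrm{id}-\calK^\beta$ has vanishing $q$, $\ell$ and $v$ components. Its $\theta$ component then vanishes by Lemma~\ref{planar}, and finally so does its $k$ component. So the Leray--Schauder degree is $\pm1$. Since $\calG$ is convex the same holds for all $\beta$, and hence for $\calK_\delta$ when $\delta$ is small.

The continuation theorem~\cite{ls} now gives a compact connected set of fixed points that joins $R=R_0$ to $R=0$. In its part with $R>0$, take a component that meets $R=R_0$. The closure of this component meets $R=0$.
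\end{proof}

\begin{proposition}\label{solution}
Let $(x,R)$ be a fixed point of $\calK_\delta$. Put $h=\delta\theta$ on the core, with vacuum outside it, and
\[
\Lambda=\frac{\delta kb}{4\pi a^2\varepsilon(\delta)\,(We^{2\gamma-u})|_{y=0}} .
\]
Then $\gamma=\gamma_e$ for $r\ge1/2$, and $\Lambda g$ solves \eqref{einstein} and \eqref{euler}. If $R>0$ it is a ring, with $\max h=\delta$, $J=\Lambda$ and $M^2/J=\hat M^2$.
\end{proposition}

\begin{proof}
At a fixed point $S=\delta A/a^2$ and $vX/W=\nu\ell/\delta$. So \eqref{sdef} agrees with \eqref{sources}, and \eqref{sys} holds. Moreover $\Xi=0$, and by the definition of $\theta^*$,
\[
h+\log|K|=\mathrm{const}+\lambda\rho\quad\text{on the core},
\]
for some real $\lambda$. It remains to show that $\lambda=0$ and $Q=0$. As in~\cite{heilig,akr}, the Bianchi identity supplies the missing equations.

For $r\ge1/2$ we have $Q=2\,\partial(\gamma-\gamma_e)\,\partial W$, where $\gamma-\gamma_e$ is harmonic and even in $\rho$. Hence $Q$ extends smoothly across the axis by $Q(-\bar\zeta)=-\overline{Q(\zeta)}$. Since $\int H=0$, we have $Q=O(|\zeta|^{-2})$, and therefore $\int_{\mathbb C}\bar\partial Q=0$. By \eqref{bianchi}, the core and its mirror image each contribute $-\frac\lambda4\int S(\varepsilon+p)$ to this integral. So $\lambda=0$, which is \eqref{euler}. Then $Q$ is entire and decays, so $Q=0$. Consequently $\gamma-\gamma_e$ is constant for $r\ge1/2$, and it vanishes at infinity.

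Lemma~\ref{exterior} gives regularity on the axis and asymptotic flatness. The lapse $W/\sqrt X$ is continuous and positive, with a positive limit at infinity. The sources are bounded, and they are H\"older continuous if $\varepsilon$ is, so elliptic regularity gives the required smoothness.
\end{proof}

In the theorems, $\mathbf g=\Lambda g$ is the physical metric, and $\Omega$ and $E_0$ refer to its time coordinate normalized at infinity. Families of rings carry the topology of locally uniform convergence of $\mathbf g$ in the normalized coordinates.

\begin{theorem}\label{main} \textbf{(Black hole limit)}.
Fix an equation of state satisfying \emph{(H)}, or a distribution function \eqref{ansatz} satisfying \eqref{phicond}, and let $N>1$. For every sufficiently small $\delta>0$ there is a connected family of rings for this matter model, all with $\max h=\delta$, on which the coordinate radius $R$ ranges over an interval $(0,R_0]$, and which has the following properties.
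\begin{itemize}
\item[(a)] The angular momentum $J$ stays between two positive constants.
\item[(b)] As $R\to0$ the matter shrinks to the origin, and $J^{-1}\mathbf g$ converges, smoothly on compact subsets of $\RR\times(\RR^3\setminus\{0\})$, to the exterior of the extreme Kerr black hole of unit mass. Moreover
\[
M^2/J=1+O(R),\qquad E_0=O(R),\qquad 2M\Omega\to1 .
\]
In particular the redshift diverges, and a sequence of the metrics $\mathbf g$ themselves converges to an extreme Kerr exterior of finite positive mass.
\item[(c)] The ratio $J/M^2$ takes every value in $(1,N]$.
\item[(d)] In the coordinates $t,\rho,z$ and the corotating angle, a sequence with $R\to0$ converges to a regular solution that still contains the body. Its harmonic map is at distance $O(1/|\zeta|)$ from that of the near-horizon geometry at infinity.
\end{itemize}
\end{theorem}

\begin{proof}
By Proposition~\ref{thin} we can choose $R_0$ so large that the thin ring limit at $R_0$ has $\hat M^2<1/N$. For small $\delta$ every fixed point with $R=R_0$ then satisfies the same inequality. Take the family given by Propositions~\ref{fixed} and~\ref{solution}. From now on $\delta$ is fixed.

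The fixed points with $0\le R\le R_0$ form a compact set, on which $\Lambda$ is continuous and positive. This proves (a). In corotating coordinates the metric involves $\omega$ only through $\Omega-\omega$, which is continuous on this set. So compactness, Proposition~\ref{solution} at $R=0$, and \eqref{dbound} prove (d).

For $|\hat\zeta|\ge3R$ the model is the extreme Kerr map, and
\[
\dist\le CR/|\hat\zeta|,\qquad|B-1|\le CR^2/|\hat\zeta|^2 .
\]
By Lemmas~\ref{interior} and~\ref{axis}, $X/(R\rho)^2$ and the gradient of $\hat\omega$ converge smoothly away from the origin to their Kerr values. So does $\hat\omega$, by the uniform decay in \eqref{asympt}, and so does $\xi$, by \eqref{gammae}. This is the convergence of the metric. Comparing \eqref{asympt} with the expansion of $X_K$ gives $|\hat M-1|\le CR$.

The Killing field normalized at infinity is $RK$, where $K$ is the field used in the construction. Since $|K|$ is bounded on the core, $E_0=O(R)$. The product $M\Omega$ equals $\hat M\hat\Omega$, where $\hat\Omega$ is the angular velocity with respect to $\hat t$. By compactness, $\hat\Omega-\hat\omega=O(R)$ on $|\hat\zeta|=3R$. By \eqref{omegalip}, $\hat\omega$ is uniformly Lipschitz in $\hat\zeta$ outside this circle. Its limit tends to $1/2$ at the origin, so $\hat\Omega\to1/2$. This proves (b).

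Finally, $M^2/J$ is continuous on the connected family, is less than $1/N$ at $R=R_0$, and tends to $1$ as $R\to0$. This proves (c).
\end{proof}

\begin{theorem}\label{string} \textbf{(String limit)}.
For each $R>0$ there is a stationary, axisymmetric, asymptotically flat vacuum metric $g_R$ with unit angular momentum, which is smooth off a circle. Its meridional metric is conical at that circle, with deficit angle $D(R)\in(0,2\pi)$. For every matter model as in Theorem~\ref{main}, there are rings with $\max h\to0$ for which $J^{-1}\mathbf g\to g_R$ smoothly away from the circle. As $R\to0$, $g_R$ converges to the extreme Kerr exterior, and the deficit angle tends to $D(0)\in(0,2\pi)$.
\end{theorem}

\begin{proof}
Let $g_R$ be the limit in Proposition~\ref{thin}. Its properties are given by Lemma~\ref{exterior} and Proposition~\ref{deficit}. Take $R_0\ge R$, and let $\delta\to0$ in the rings of Propositions~\ref{fixed} and~\ref{solution}. Then $W,u,\omega$ converge away from the ring. So does $\gamma$, since it equals $\gamma_e$ for $r\ge1/2$ and satisfies \eqref{Q}. The last statement follows from \eqref{dbound}, as in the preceding proof, and from the continuity of $D$.
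\end{proof}

\section{Conclusions and outlook}\label{outlook}

Rotating equilibria of ordinary matter are not separated from black holes by any gap of Buchdahl type. No extreme matter properties are involved: $p/\varepsilon=O(\delta)$ throughout, and the maximal density is constant along each family.

The examples discussed in~\cite{hru} include the King, Woolley--Dickens and Wilson models. These satisfy \eqref{phicond} with $\kappa=1$, $0$ and $2$. Every polytropic distribution $\phi=\calE_+^\kappa$ with $\kappa>-1$ is covered as well. This includes $\kappa\ge7/2$, for which the regular Newtonian spheres extend to infinity. On the fluid side, (H) holds for all polytropes, for the degenerate Fermi gas and for incompressible matter. These are the equations of state used in the computations of~\cite{akm,fha}.

Some questions remain. We have constructed a connected family, but have not shown that it is a curve, or that it continues to Newtonian rings. The rings are thin, because $\delta$ is small. The distribution function \eqref{ansatz} depends on the energy in a rotating frame, and differs from the product ansatz of~\cite{aal}. Since Section~\ref{analysis} uses little about the sources beyond their size and sign, it should be useful for that ansatz too, and for differential rotation. We make no claim about stability.

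\appendix

\section{Local estimates}

The equations \eqref{eqmap} are invariant under dilations of $\zeta$, under multiplication of $W$ by a constant, and under multiplication of $X$ and $\eta$ by a common constant, provided the sources are scaled accordingly. The following lemmas are applied after such normalizations. The linear theory we use can be found in~\cite{gt}.

\begin{lemma}\label{interior}
On a disc let $W$ and $1/W$ be bounded in $C^1$, $\eta_0$ in $W^{1,\infty-}$, and $u$, $Y$, $f_2$ in $L^\infty$. If $(u,\eta_0+\nabla Y)$ solves \eqref{eqmap}, then $u$ and $Y$ are bounded in $W^{2,\infty-}$ on smaller discs. The same holds up to a smooth boundary with smooth Dirichlet data. In vacuum, with $W$ and $\eta_0$ smooth, all derivatives are bounded.
\end{lemma}

\begin{proof}
The equation for $Y$ is uniformly elliptic. The De Giorgi--Nash and Caccioppoli estimates give $\int_{B_s}|\nabla Y|^2\le Cs^{2\alpha}$ on discs of radius $s$, for some $\alpha>0$. So $F$ satisfies a Morrey bound, and $u$ is H\"older continuous. Schauder theory then bounds $\nabla Y$, and the Calder\'on--Zygmund estimates apply first to $u$ and then to $Y$. Higher derivatives follow by iteration.
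\end{proof}

\begin{lemma}\label{axis}
On a half-disc centred on the axis let $W=\rho B$, with $B$ smooth, positive and even in $\rho$. Let $(u,\nabla\calY)$ solve the vacuum equations \eqref{eqmap} for $\rho>0$, with $\sigma=u-2\log\rho$ and $\calY/\rho^2$ bounded. Then $\sigma$ and $\omega$ are smooth and even in $\rho$. On smaller half-discs, $\sigma$, $\nabla\omega$ and their derivatives are bounded in terms of $B$ and the assumed bounds.
\end{lemma}

\begin{proof}
Test the equation for $\calY$ with $\chi^2\calY$. This gives $\int\chi^2WF\le C\int\rho|\nabla\chi|^2$, and the right side stays bounded as a linear cut-off at the axis is removed. Thus $\int\rho^3|\nabla\omega|^2\le C$ locally. Regarding $\rho$ as a radial variable in $\RR^4$ and in $\RR^2$ respectively, we have
\begin{align}
\dv_{\RR^5}\big(e^{2\sigma}B^{-1}\nabla\omega\big)&=0,\label{five}\\
\dv_{\RR^3}(B\nabla\sigma)&=-\rho^2e^{2\sigma}B^{-1}|\nabla\omega|^2-2B_\rho/\rho .\label{three}
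\end{align}
The axis has zero capacity, so $\omega$ is an $H^1$ solution of \eqref{five} across it. By De Giorgi--Nash its oscillation is bounded. Lemma~\ref{interior} on discs of radius $\rho/2$ gives $|\nabla\sigma|\le C/\rho$, and \eqref{five} on these discs then gives $|\nabla\omega|\le C/\rho$. So the right side of \eqref{three} is bounded. As $\sigma$ is bounded, \eqref{three} holds across the axis, and $\sigma\in C^{1,\alpha}$. Applying Schauder estimates alternately to \eqref{five} and \eqref{three} completes the proof.
\end{proof}

\section{The Newtonian cross-section}

The symmetry argument in the next proof is due to Lions~\cite{lions}.

\begin{lemma}\label{planar}
Let $\beta\in\calG$ and $b=b_\beta$. Among the functions $\theta\in C^1(\DD)$ that are even in $y_2$ and negative on $\partial\DD$, the only solution of $\theta=\calN\Phi[b\beta(\theta)]$ is $\theta_\beta$. It satisfies
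\begin{equation}\label{pohozaev}
\Big(\int b\beta(\theta)\Big)^2=8\pi\int b\hat\beta(\theta).
\end{equation}
For $\beta(s)=s_+^2$, the linearized equation has no non-zero solution that is even in $y_2$.
\end{lemma}

\begin{proof}
The function $\theta_\beta$ is a solution. Conversely, let $\theta=\Phi[b\beta(\theta)]+\lambda y_1+\lambda'$. Multiply the $y_1$-derivative of this identity by $\beta(\theta)$ and integrate. The left side gives $\int\partial_1\hat\beta(\theta)=0$, and the term with $\Phi$ vanishes by antisymmetry of its kernel. Hence $\lambda=0$. The same formula extends $\theta$ to $\RR^2$. The extension is negative outside $\DD$ by the maximum principle, so it solves $-\Delta\theta=b\beta(\theta)$ everywhere. Multiplying by $y\cdot\nabla\theta$ and integrating gives \eqref{pohozaev}.

Let $V(s)$ be the area of $\{\theta>s\}$, and let $I(s)=\int_{\theta>s}b\beta(\theta)$. For almost every $s\in(0,1)$ we have $I(s)=\int_{\theta=s}|\nabla\theta|$. The coarea formula, the Cauchy--Schwarz inequality and the isoperimetric inequality give $-V'I\ge4\pi V$. Hence
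\[
I(0)^2\ge\int_0^1-(I^2)'\,ds\ge8\pi\int_0^1b\beta(s)V(s)\,ds=8\pi\int b\hat\beta(\theta).
\]
By \eqref{pohozaev}, equality holds throughout. So the superlevel sets are discs, and $|\nabla\theta|$ is constant on each boundary circle. It is non-zero there by Hopf's lemma. The circles are thus parallel curves, and so concentric. Therefore $\theta$ is radial and decreasing about some point. Evenness and $\int_\DD y_1\theta=0$ force this point to be the origin. Uniqueness for \eqref{cylinder} gives $\theta=\theta_\beta$.

Now let $\beta(s)=s_+^2$ and $\mathcal V=2b(\theta_\beta)_+$. A solution $\psi$ of the linearized equation differs from $\Phi[\mathcal V\psi]$ by an affine function of $y_1$, and satisfies $\psi(0)=0$ and $\int_\DD y_1\psi=0$. With $s=|y|$, its cosine coefficients satisfy
\[
\psi_j''+s^{-1}\psi_j'-j^2s^{-2}\psi_j+\mathcal V\psi_j=0 .
\]
For $j=0$, the condition $\psi(0)=0$ gives $\psi_0=0$. For $j=1$, the regular solutions are the multiples of $\theta_\beta'<0$, and the integral condition excludes them. For $j\ge2$, $\psi_j$ extends to a solution on $(0,\infty)$ that decays like $s^{-j}$. Writing $\psi_j=\theta_\beta'\,\tilde\psi$ and integrating by parts gives
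\[
\int_0^\infty(\theta_\beta')^2\big((\tilde\psi')^2+(j^2-1)s^{-2}\tilde\psi^2\big)\,s\,ds=0,
\]
so $\psi_j=0$.
\end{proof}

\end{document}
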